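\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title{Measured descent in bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Krauthgamer, Lee, Mendel and Naor embedded every $n$-point metric space $X$ into Hilbert space with distortion $O(\sqrt{\alpha_X\log n})$. Here $\alpha_X=O(\log\lambda)$ measures the decomposability of $X$, and $\lambda$ is its doubling constant. We show that the same distortion is attained in dimension $O(\log\lambda\cdot\log\log\lambda)$, independently of $n$. In dimension $O(\log\lambda)$ we lose only an arbitrarily small power of $\log\lambda$. In particular, doubling metrics embed in constant dimension with the optimal distortion $O(\sqrt{\log n})$. The previous bound in constant dimension was $(\log n)^{1+\gamma}$, for any fixed $\gamma>0$.

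The method also gives a sharp form of Assouad's theorem: the $(1-\e)$-snowflake of any doubling space embeds in $\R^{O(\log\lambda)}$ with distortion $O_\lambda(\e^{-1/2})$. This answers questions of Naor and Neiman and of Ryoo. Finally, we determine the tradeoff between dimension and distortion for embeddings of doubling metrics into $\ell_p$, for all $p\ge2$.
\end{abstract}

\section{Introduction}

A Euclidean embedding of a finite metric space is judged by its distortion and its dimension. For a general $n$-point space both can be made $O(\log n)$ \cite{Bou,JL}. One expects better bounds when the space is intrinsically low-dimensional, and for the distortion this is well understood. The measured descent theorem of Krauthgamer, Lee, Mendel and Naor \cite{KLMN} gives distortion $O(\sqrt{\log\lambda\cdot\log n})$ for spaces with doubling constant $\lambda$, and Jaffe, Lee and Moharrami \cite{JLM} showed that this is tight throughout the range of $\lambda$. The dimension needed for this distortion, however, has stayed at $O(\log n)$, even for $\lambda=O(1)$. It cannot be lowered by a general dimension reduction theorem, since a doubling subset of Hilbert space need not embed in any finite-dimensional space \cite{OAI}.

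The square root in these bounds comes from placing different scales in orthogonal subspaces. In bounded dimension the subspaces must be reused, and the contributions of the scales may then add up linearly. We introduce an operation, which we call \emph{flattening}, that makes room for new scales. It perturbs a map so that on small balls its difference quotients lie near a subspace of small dimension. The next scales are then added in the orthogonal complement. A potential function shows that the total cost of all the flattenings is negligible.

\myparagraph{Applications} We obtain the measured descent bound in a dimension that does not depend on $n$. We also get the optimal dependence on the snowflaking in Assouad's theorem with bounded dimension, and optimal low-dimensional embeddings of doubling metrics into $\ell_p$.

\subsection{Notation}

Balls $B(x,r)$ are open. The doubling constant $\lambda_X$ is the smallest number of balls of radius $r/2$ that always suffices to cover a ball of radius $r$, and we put $\lambda=\max\{\lambda_X,4\}$. An $r$-net is a maximal set with pairwise distances at least $r$. We write $c_Y(X)$ for the least distortion of an embedding of $X$ into $Y$.

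The Euclidean norm is $|\cdot|$ and $\B$ is the unit ball of $\R^N$. For a matrix, $\|\cdot\|$ is the operator norm and $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values. For an ordered pair $e=(y,z)$ of distinct points, set
$$
\nabla_eF=\frac{F(y)-F(z)}{d(y,z)},\qquad d(x,e)=\max\{d(x,y),d(x,z)\}.
$$

\myparagraph{Metric decomposition} A partition $\cP$ is $\Delta$-bounded if its clusters have diameter at most $\Delta$. The cluster containing $x$ is $\cP(x)$. As in \cite{KLMN}, $\alpha_X$ is the infimum of those $\alpha\ge1$ such that for every $u\in\Z$ some random $2^u$-bounded partition satisfies $\Pr[B(x,2^u/\alpha)\subseteq\cP(x)]\ge\frac12$ for all $x$. We use two known facts. First, $\alpha_X=O(\log\lambda)$ \cite{GKL}. Second, by \cite[Lemma 1.7]{KLMN}, which builds on \cite{CKR,FRT}, for every $u\in\Z$ there is a random $2^u$-bounded partition such that for all $x$,
\begin{equation}\label{eq:ckr}
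\Pr\left[B\left(x,\frac{2^u}{16+16\log(|B(x,2^u)|/|B(x,2^{u-3})|)}\right)\subseteq\cP(x)\right]\ge\frac12.
\end{equation}

\subsection{Results}

Our main result strengthens the Euclidean case of the padded embedding theorem \cite[Theorem 1.4]{KLMN}.

\begin{theorem}[Padded embedding in bounded dimension]\label{thm:main}
There is a universal constant $C$ such that for every $n$-point metric space $X$ and every integer $D\ge C\log\lambda$,
$$
c_{\ell_2^D}(X)\le C(\log\lambda)^{(C\log\lambda)/D}\sqrt{\alpha_X\log n}.
$$
In particular, distortion $O(\sqrt{\alpha_X\log n})$ is attained in dimension $O(\log\lambda\cdot\log\log\lambda)$.
\end{theorem}

The same holds in $\ell_p$ for $1\le p\le2$, because $\ell_2^D$ embeds in $\ell_p^{O(D)}$ with distortion $O(1)$ \cite{FLM}.

The closest earlier results are the following. Abraham, Bartal and Neiman \cite{ABN} obtained distortion $O((\log n)^{1+\gamma})$ in dimension $O(\gamma^{-1}\log\lambda)$. Chan, Gupta and Talwar \cite{CGT} obtained distortion $O(\log n\sqrt{(\log\lambda)/D})$ for $D$ between $\log\lambda\cdot\log\log n$ and $\log n$. For fixed $\lambda$, neither gives distortion $O(\sqrt{\log n})$ in dimension $o(\log n)$.

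For fixed $\lambda$ the distortion in Theorem~\ref{thm:main} is optimal, even in infinite dimension \cite{Laa,GKL}. Dimension $\Omega(\log\lambda)$ is necessary, by a volume argument applied to large grids. The ideal statement would be distortion $O(\sqrt{\log\lambda\cdot\log n})$ in dimension $O(\log\lambda)$, with both constants universal. We fall short of this by a factor $\log\log\lambda$ in the dimension, or by a factor $(\log\lambda)^\gamma$ in the distortion; see Remark~\ref{rem:gap}.

\myparagraph{Snowflakes} Assouad \cite{Ass} proved that $(X,d^{1-\e})$ embeds in some $\R^D$ whenever $X$ is doubling. Naor and Neiman \cite{NN} achieved $D=O(\gamma^{-1}\log\lambda)$ with distortion $O((\e^{-1}\log\lambda)^{1+\gamma})$. In Hilbert space the optimal dependence on $\e$ is $\e^{-1/2}$ \cite{LMN}. Tao \cite{Tao} attained it in bounded dimension for the Heisenberg group, and Ryoo \cite{Ryoo} for all Carnot groups. The next theorem settles the general case \cite[Question 1.1]{Ryoo}. It also answers \cite[Question 2]{NN}, which asks only for an embedding with a doubling image.

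\begin{theorem}[Sharp Assouad embedding]\label{thm:snow}
Let $(X,d)$ be a doubling metric space, finite or not, and let $0<\gamma\le1$ and $0<\e\le\frac12$. Then $(X,d^{1-\e})$ embeds in $\ell_2^{O(\gamma^{-1}\log\lambda)}$ with distortion $O_\gamma\big((\log\lambda)^{1+\gamma}/\sqrt\e\big)$.
\end{theorem}

\myparagraph{$\ell_p$ embeddings} For $p>2$ and fixed $\lambda$, the bound $O((\log n)^{1/p})$ of \cite{KLMN} is impossible in bounded dimension. Indeed, $\ell_p^D$ is $D^{1/2-1/p}$-isomorphic to $\ell_2^D$, so the doubling examples of \cite{Laa,GKL} need distortion $\Omega(\sqrt{\log n}/D^{1/2-1/p})$ in $\ell_p^D$. We show that this lower bound is attained.

\begin{theorem}\label{thm:lp}
There is a universal constant $C$ such that for every $n$-point metric space $X$, every $2\le p\le\infty$, and $C\log\lambda\le D\le C\log\lambda\cdot\log n$,
$$c_{\ell_p^D}(X)\le(\log\lambda)^{O(1)}\frac{\sqrt{\log n}}{D^{1/2-1/p}}.$$
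\end{theorem}

\subsection{The main technical lemmas}

The first lemma is the measured descent embedding, rearranged so that each scale has its own map. The ideas are those of \cite{KLMN}; compare \cite{Lee}. A proof is given in Section~\ref{sec:flat}.

\begin{lemma}\label{lem:scales}
Let $(X,d)$ have $n$ points, let $\alpha=2\alpha_X$, and let $I\subset\Z$ be a finite interval. Let $d'$ be a pseudometric with $d-2^{\min I}/(200\alpha)\le d'\le d$. Then there are maps $f_j:X\to\ell_2$, $j\in I$, which are $O(\alpha)$-Lipschitz with respect to $d'$ and satisfy $|f_j|\le O(\alpha)2^j$, such that
\begin{enumerate}
\item $|f_j(x)-f_j(y)|\ge d(x,y)$ whenever $2^j\le d(x,y)<2^{j+1}$;
\item $\sum_{j\in I}|f_j(x)-f_j(y)|^2\le O(\alpha\log n)\,d'(x,y)^2$ for all $x,y$.
\end{enumerate}
\end{lemma}

\myparagraph{The main embedding lemma} Say that $X$ has \emph{dimension $k$ above $r_0$} if, for all $R\ge r\ge r_0$, every $r$-separated subset of a ball of radius $R$ has at most $(2R/r)^k$ points. Iterating the doubling condition shows that every space has dimension $2\log_2\lambda$ above any $r_0>0$.

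\begin{lemma}[Main embedding lemma]\label{lem:main}
There is a universal constant $C$ with the following property. Let $k\ge1$, let $N\ge Ck$ be a multiple of $12$, let $0\le\e\le k/N$, and put $\Upsilon=CN^{Ck/N}$. Let $I\subset\Z$ be a finite interval, and let $(X,d)$ be a finite metric space of dimension $k$ above $N^{-C}2^{\min I}$. Suppose that $f_j:X\to\ell_2$, $j\in I$, are $N$-Lipschitz with $|f_j|\le N2^j$, and that $L>0$ satisfies $L^2\ge\min\{|I|,1/\e\}$ and
\begin{equation}\label{eq:L}
\sum_{j\in I}2^{-2\e j}|f_j(x)-f_j(y)|^2\le L^2d(x,y)^{2-2\e}\qquad(x,y\in X).
\end{equation}
Then there is $F:X\to\R^{3N}$ with $|F|\le N^CL2^{(1-\e)\max I}$ such that
\begin{enumerate}
\item $|F(x)-F(y)|\le\Upsilon L\,d(x,y)^{1-\e}$ for all $x,y$;
\item $|F(x)-F(y)|\ge d(x,y)^{1-\e}/\Upsilon$ whenever some $j\in I$ satisfies $2^{j-1}\le d(x,y)\le2^{j+1}$ and $|f_j(x)-f_j(y)|\ge d(x,y)$.
\end{enumerate}
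\end{lemma}

Theorem~\ref{thm:main} follows by the standard device of collapsing very small distances, which leaves $O(\log n)$ scales to be treated at a time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $D\le\max\{C,\log\lambda\}\log\lambda$. Let $k=4\log_2\lambda$, and let $N$ be the largest multiple of $12$ with $6N\le D$. Then $N\le n^{O(1)}$, since $\lambda_X\le n$. Let $M=\lceil C'\log n\rceil$ for a large universal constant $C'$. For $b\in\Z$ put $I_b=\Z\cap[bM,(b+1)M)$.

Let $d_b$ be the shortest-path pseudometric obtained from $d$ by giving length zero to all pairs at distance at most $2^{(b-1)M}$. Then $d-n2^{(b-1)M}\le d_b\le d$. For $R\ge n2^{(b-1)M}$, a $d_b$-ball of radius $R$ lies in a $d$-ball of radius $2R$. So the metric quotient of $(X,d_b)$ has dimension $k$ above $n2^{(b-1)M}$.

Apply Lemma~\ref{lem:scales} with $I_b$ and $d_b$. Then apply Lemma~\ref{lem:main} to the quotient, with $\e=0$ and $L=O(\sqrt{\alpha_X\log n})$. This gives a map $F_b$ for each of the finitely many $b$ such that $I_b$ contains some $\lfloor\log_2d(x,y)\rfloor$. Put
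$$F=\Big(\sum_{b\text{ even}}F_b,\ \sum_{b\text{ odd}}F_b\Big):X\to\R^{6N}.$$
Suppose $\lfloor\log_2d(x,y)\rfloor\in I_b$. The maps $F_{b'}$ with $b'\ge b+2$ agree at $x$ and $y$. Those with $b'\le b-2$ contribute at most $N^{O(1)}L2^{-M}d(x,y)\le d(x,y)/(4\Upsilon)$ in total. The three remaining maps are $\Upsilon L$-Lipschitz. Since $d_b(x,y)\ge d(x,y)/2$, we also have $|F_b(x)-F_b(y)|\ge d(x,y)/(2\Upsilon)$, and $F_b$ is the only one of the three in its sum. Thus the distortion is $O(\Upsilon^2L)$. Finally, $N^{k/N}=O(k^{k/N})$.
\end{proof}

\section{Flattening}\label{sec:flat}

In this section we develop the flattening operation and use it to prove Lemma~\ref{lem:main}. We first construct the single-scale maps.

\begin{proof}[Proof of Lemma~\ref{lem:scales}]
Put $v_j(x)=\log_2(|B(x,2^{j+2})|/|B(x,2^{j-4})|)$. For each power of two $t\in[1,\alpha]$, let $A_{j,t}=\{x:v_j(x)\ge t\}$. Draw a $2^{j-1}$-bounded partition $\cP$, with equal probabilities from \eqref{eq:ckr} or from the definition of $\alpha_X$. Give its clusters independent uniform labels $\beta(\cdot)\in\{0,1\}$. With the convention $d'(z,\emptyset)=\infty$, define
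$$
f_{j,t}(z)=\beta(\cP(z))\min\Big\{t\,d'(z,X\setminus\cP(z)),\ \big(2^{j-6}-d'(z,A_{j,t})\big)_+\Big\}.
$$
This function is $t$-Lipschitz for $d'$ and bounded by $2^j$. View it as taking values in $L_2$ of the probability space, and let $f_j=1600\bigoplus_tf_{j,t}$.

Suppose $2^j\le d(x,y)<2^{j+1}$. The balls of radius $2^{j-4}$ about $x$ and $y$ are disjoint, and they lie in both balls of radius $2^{j+2}$. So we may assume $v_j(x)\ge1$. Take the largest $t$ with $x\in A_{j,t}$. Then $v_j(x)<2t$ or $\alpha<2t$. In either case, with probability at least $\frac14$ we have $d(x,X\setminus\cP(x))\ge2^j/(96t)$, and hence $d'(x,X\setminus\cP(x))\ge2^j/(200t)$. As $\cP(x)\ne\cP(y)$, with probability at least $\frac1{16}$ we have $f_{j,t}(x)\ge2^j/200$ and $f_{j,t}(y)=0$. This gives the first assertion.

If $f_{j,t}(z)\neq0$ then $d(z,A_{j,t})\le2^{j-5}$, and so $|B(z,2^{j+3})|\ge2^t|B(z,2^{j-5})|$. For fixed $z$ and $t$, this happens for at most $8t^{-1}\log_2n$ values of $j$. The sum in the second assertion is therefore at most $\sum_tt^2\cdot O(t^{-1}\log n)\,d'(x,y)^2=O(\alpha\log n)\,d'(x,y)^2$.
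\end{proof}

\subsection{A potential and a convex function}

For a finite set $S\subset\R^N$, let $w_j(S)$ be the least $w$ such that $S$ lies within distance $w$ of a $j$-dimensional linear subspace. Let $\Delta_j(S)$ be the largest Gram determinant of $j$ vectors from $S$, with $\Delta_0=1$. Define
$$
\Psi(S)=\int_0^\infty\max_{j\ge0}\,\log\frac{\Delta_j(S)}{t^j}\,dt\in[0,\infty).
$$
Roughly, $\Psi(S)$ is the sum of the squared semi-axes of $\conv(\pm S)$. The use of volumes to bound a number of independent directions is inspired by the finite-dimensionality arguments of Colding--Minicozzi and Kleiner \cite{CM,Kle}.

\begin{lemma}\label{lem:psi}
The potential has the following properties.
\begin{enumerate}
\item[(i)] If $\|J\|\le1$ and $S'\subseteq J\conv(\pm S)$, then $\Psi(S')\le\Psi(S)$.
\item[(ii)] If finite families $(V_a)$ and $(V'_a)$ in $\R^N$ satisfy $|\langle V_a,V_b\rangle-\langle V'_a,V'_b\rangle|\le\tau$ for all $a,b$, then $|\Psi(\{V_a\})-\Psi(\{V'_a\})|\le8N^3\tau$.
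\item[(iii)] If $0\preceq H\preceq\frac12\Id$, then $\Psi((\Id-H)S)\le\Psi(S)-\tr(ZH)$ for some $Z\succeq0$ with $\sigma_j(Z)\ge w_{j-1}(S)^2/(4N)$ for $1\le j\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The volume of a parallelepiped is convex in each edge vector and does not increase under $J$.

(ii) Consider the vectors $(\sqrt{1-\beta}\,V_a,\sqrt\beta\,V_a')\in\R^{2N}$ for $\beta\in[0,1]$. Their inner products are affine in $\beta$. Let $\Lambda(\beta,t)$ be the integrand of $\Psi$ for this family. For fixed $t$ it is the logarithm of a maximum of finitely many polynomials in $\beta$, one of which is $1$. So it is Lipschitz in $\beta$, and almost everywhere $\partial_\beta\Lambda=\tr(\Gamma^{-1}\partial_\beta\Gamma)$. Here $\Gamma$ is the Gram matrix of a maximizing tuple, of some size $j\le2N$, and the derivative is zero if $j=0$.

By Cramer's rule the diagonal entries of $\Gamma^{-1}$, and hence all its entries, are at most $\Delta_{j-1}/\Delta_j$ in absolute value. The size $j$ can be maximizing only if $t\le\Delta_j/\Delta_{j-1}$. Hence $\int_0^\infty|\partial_\beta\Lambda|\,dt\le\sum_{j\le2N}\tau j^2\le8N^3\tau$. Now integrate over $\beta$.

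(iii) Let $S'=(\Id-H)S$. Partition $(0,\infty)$ into intervals $U_j$ on which the maximum for $S'$ is attained at $j$. For $j\ge1$ with $U_j\ne\emptyset$, fix a tuple attaining $\Delta_j(S')$, and let $Q_j$ be the orthogonal projection onto its span. We have $(\Id-H)^{-2}\succeq\Id+2H$, and $1+2a\ge\exp(a)$ for $a\in[0,\frac12]$. So the preimage of this tuple shows that $\Delta_j(S)\ge\Delta_j(S')\exp(\tr(Q_jH))$. The stated inequality follows with $Z=\sum_{j\ge1}|U_j|Q_j$.

If $t\in U_l$ then $\Delta_{l+1}(S')\le t\Delta_l(S')$, so $w_l(S')^2\le t$. Thus the interval $(0,w_{j-1}(S')^2)$ is covered by the $U_l$ with $j\le l\le N$. One of these has length at least $w_{j-1}(S')^2/N\ge w_{j-1}(S)^2/(4N)$, and its $Q_l$ has rank at least $j$.
\end{proof}

Next we need a convex function with bounded gradient that is substantially curved near each of many prescribed points. We use the potential of an entropic optimal transport problem, that is, Sinkhorn scaling.

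\begin{lemma}\label{lem:convex}
For any $y_1,\dots,y_K\in\R^N$ there is a smooth $\varphi:\R^N\to\R$ such that $|\nabla\varphi|\le1$, $0\preceq D^2\varphi\preceq\Id$, the Hessian $D^2\varphi$ is $8$-Lipschitz in operator norm, and
$$\det D^2\varphi(y)\ge(CN)^{-N}K^{-2}\qquad\text{whenever }\min_a|y-y_a|\le1.$$
Here $C$ is a universal constant.
\end{lemma}

\begin{proof}
Let $\nu$ be the uniform probability measure on $\B$, and put $h(q)=\log\sum_a\exp(\langle q,y_a\rangle+t_a)$. Choose $(t_a)$ to minimize $\int h\,d\nu$ subject to $\sum_at_a=0$. A minimum exists because $h\ge\max_at_a-\max_a|y_a|$ on $\B$. At the minimum,
$$\int\exp(\langle q,y_a\rangle+t_a-h(q))\,d\nu(q)=1/K\qquad\text{for every }a.$$
Let $\varphi(y)=\log\int\exp(\langle q,y\rangle-h(q))\,d\nu(q)$. Let $\nu_y$ be the probability measure whose $\nu$-density is proportional to this integrand. The first three derivatives of $\varphi$ are the mean, the covariance and the third central moment of $\nu_y$. Since $\nu_y$ is supported on $\B$, the upper bounds follow.

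The $\nu$-density of $\nu_{y_a}$ is $K\exp(\langle q,y_a\rangle+t_a-h(q))\le K$. So that of $\nu_y$ is at most $8K$ when $|y-y_a|\le1$, and the differential entropy of $\nu_y$ is then at least $\log(\mathrm{vol}(\B)/(8K))$. Gaussians maximize entropy for a given covariance, and $\mathrm{vol}(\B)\ge(2/\sqrt N)^N$. This gives the bound on the determinant.
\end{proof}

\subsection{The flattening lemma}

For the rest of this section we work in the setting of Lemma~\ref{lem:main}, with $N=12m\ge C_1k$ and $\delta=2^{-\lceil C_0\log_2N\rceil}$. The symbol $\Pi$ denotes a factor of the form
$$\Pi=N^{O(1)}\delta^{-O(k/N)},$$
which may change from one occurrence to the next. The implied constants are universal and do not depend on $C_0$ or $C_1$. Only finitely many such factors occur, so we can fix $C_0$ and $C_1$ large enough that each is at most $\delta^{-1/10}$. Note that $\log(1/\delta)\le\Pi$. All nets below have scale at least $\delta^{31}2^{\min I}$, so the dimension hypothesis applies to them.

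\myparagraph{Partitions of unity} For every scale $R$ there are functions $\eta_c\ge0$ supported in $B(c,3R)$, indexed by the points $c$ of an $R$-net, such that $\chi_c=\eta_c^2$ satisfies $\sum_c\chi_c=1$ and
\begin{equation}\label{eq:pou}
\Big(\sum_c|\nabla_e\eta_c|^2\Big)^{1/2}+\sum_c|\nabla_e\chi_c|\le O(k/R)\qquad\text{for all pairs }e.
\end{equation}
To see this, let $\phi_c(y)=(\exp(3k-kd(y,c)/R)-1)_+$. The vector $\phi(y)=(\phi_c(y))_c$ has at most $6^k$ nonzero entries, and one of them is at least $\exp(2k)-1$. For $e=(y,z)$ we have $|\nabla_e\phi_c|\le(k/R)(\phi_c(y)+\phi_c(z)+1)$, and hence $|\nabla_e\phi|\le O(k/R)\max\{|\phi(y)|,|\phi(z)|\}$. Take $\eta=\phi/|\phi|$ and apply Cauchy--Schwarz.

\myparagraph{Slopes} For $F:X\to\R^N$, define the symmetric set
$$S_R(F,x)=\{\exp(-d(x,e)/R)\,\nabla_eF:\ e\text{ a pair in }X\}.$$
Its convex hull increases with $R$, and
\begin{equation}\label{eq:slow}
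S_R(F,x)\subseteq\exp(d(x,x')/R)\conv S_R(F,x').
\end{equation}

\begin{lemma}[Flattening]\label{lem:flat}
Let $F:X\to\R^N$, $r=\delta^{20}R$ and $s(x)=w_m(S_R(F,x))$. There is $F':X\to\R^N$ such that for every $x$:
\begin{enumerate}
\item[(a)] $|F'(x)-F(x)|\le\delta^8Rs(x)$;
\item[(b)] $|\nabla_eF'|^2\le|\nabla_eF|^2+\delta^3s(x)^2$ whenever $d(x,e)\le R$;
\item[(c)] $w_m(S_r(F',x))\le2s(x)$ and $w_{3m}(S_r(F',x))\le\delta^3s(x)$;
\item[(d)] $\Psi(S_r(F',x))\le\Psi(S_R(F,x))-s(x)^2/\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:slow}, $s(x)\le\exp(d(x,x')/R)s(x')$. If $s$ vanishes somewhere then it vanishes identically, and $F'=F$ works. So assume $s>0$.

Let $K_x=\conv(S_R(F,x)\cup s(x)\B)$. By John's theorem there is a positive definite matrix $M_x$ with $K_x\subseteq M_x\B\subseteq\sqrt NK_x$. Put $T_x=s(x)M_x^{-1}$. Then $0\prec T_x\preceq\Id$, and $|T_xV|\le s(x)$ for $V\in S_R(F,x)$. The $j$-th smallest eigenvalue of $T_x$ satisfies
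\begin{equation}\label{eq:T}
\sigma_{N+1-j}(T_x)\ge\frac{s(x)}{\sqrt N\max\{w_{j-1}(S_R(F,x)),s(x)\}}.
\end{equation}
By \eqref{eq:slow} and transposition,
\begin{equation}\label{eq:compare}
\|T_x^{-1}T_{x'}\|=\|T_{x'}T_x^{-1}\|\le\sqrt N\exp(2d(x,x')/R).
\end{equation}

\myparagraph{The construction} Let $\rho=\delta^{10}R$ and let $(\chi_c)$ be the partition of unity at scale $R$. Start from $F^0=F$, and for $0\le l<1/\delta$ set
$$
F^{l+1}(y)=F^l(y)-\sum_c\chi_c(y)\,\Xi_{c,l}(F^l(y)),\qquad
\Xi_{c,l}(v)=\frac{\rho s(c)}2\,T_c\nabla\varphi_{c,l}\Big(\frac{T_cv}{\rho s(c)}\Big).
$$
Here $\varphi_{c,l}$ is given by Lemma~\ref{lem:convex} for the points $T_cF^l(a)/(\rho s(c))$, where $a$ ranges over a $\delta^2\rho$-net of $B(c,3R)$. There are $K\le\delta^{-O(k)}$ such points. Note that $D\Xi_{c,l}=\frac12T_c(D^2\varphi_{c,l})T_c$. Let $F'=F^{1/\delta}$. Since $|\Xi_{c,l}|\le\rho s(c)/2$, assertion (a) follows.

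\myparagraph{The evolution of one slope} Fix $x$, and write $T=T_x$, $s=s(x)$ and $S=S_R(F,x)$. For a pair $e=(y,z)$, put $t=d(x,e)$ and $V_l=\nabla_eF^l$, and let $\Pi_e$ denote a factor $\Pi\exp(O(t/R))$. Every center $c$ that matters at $x$, $y$ or $z$ lies within $t+3R$ of $x$. We have $V_{l+1}=(\Id-H_{l,e})V_l-\xi_{l,e}$, where
$$
H_{l,e}=\sum_c\chi_c(y)\int_0^1D\Xi_{c,l}\big(\beta F^l(y)+(1-\beta)F^l(z)\big)\,d\beta,\qquad
\xi_{l,e}=\sum_c(\nabla_e\chi_c)\,\Xi_{c,l}(F^l(z)).
$$
By \eqref{eq:pou} and \eqref{eq:compare},
$$
0\preceq H_{l,e}\preceq\tfrac12\Id,\qquad\|T^{-1}H_{l,e}T^{-1}\|\le\Pi_e,\qquad|T^{-1}\xi_{l,e}|\le\Pi_e\delta^{10}s.
$$
Also $|TV_0|\le\Pi_es$. Since $\Id-H_{l,e}$ is a contraction,
$$|V_{l+1}-V_0|\le|V_l-V_0|+|H_{l,e}V_0|+|\xi_{l,e}|\le|V_l-V_0|+\Pi_es.$$
Hence, for all $l$,
\begin{equation}\label{eq:growth}
|TV_l|\le\Pi_es/\delta.
\end{equation}
It follows that $|\langle(\Id-H_{l,e})V_l,\xi_{l,e}\rangle|\le\Pi_e\delta^9s^2$. Thus $|V_{l+1}|^2\le|V_l|^2+\Pi_e\delta^9s^2$, and summing over $l$ gives (b).

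\myparagraph{One linear map for all slopes} Let $H_l=\sum_c\chi_c(x)D\Xi_{c,l}(F^l(x))$ and $\widetilde H_l=T^{-1}H_lT^{-1}$. Then $0\preceq H_l\preceq\frac12\Id$ and $\|\widetilde H_l\|\le\Pi$. Apply \eqref{eq:growth} to the pairs $(x,y)$ and $(x,z)$. Together with \eqref{eq:pou} and the Lipschitz bound on $D^2\varphi_{c,l}$, this gives $\|T^{-1}(H_{l,e}-H_l)T^{-1}\|\le\Pi_et/(\delta\rho)$. Therefore
$$
V_{l+1}=(\Id-H_l)V_l+T\zeta_l,\qquad|\zeta_l|\le\Pi_e(\delta^{-2}t/\rho+\delta^{10})s.
$$
Let $J'$ be a product of at most $1/\delta$ of the contractions $\Id-H_l$, in any order. Then $|J'v-v|\le\sum_l|H_lv|\le\Pi|Tv|/\delta$. So $\|TJ'T^{-1}\|\le\Pi/\delta$, and by transposition $\|T^{-1}J'T\|\le\Pi/\delta$ as well. With $J=(\Id-H_{1/\delta-1})\cdots(\Id-H_0)$, we conclude that
$$\nabla_eF'=J\nabla_eF+T\zeta,\qquad|\zeta|\le\Pi_e(\delta^{-4}t/\rho+\delta^8)s.$$
Multiply by $\exp(-t/r)$ and recall that $r=\delta^{10}\rho$. We find that every element of $S_r(F',x)$ has the form
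\begin{equation}\label{eq:form}
JU+T\zeta\qquad\text{with}\quad U\in\conv S,\quad|\zeta|\le\Pi\delta^6s.
\end{equation}
As $|TJU|\le\Pi s/\delta$, dropping the terms $T\zeta$ changes each inner product by at most $\Pi\delta^5s^2$. By Lemma~\ref{lem:psi}(i) and (ii),
\begin{equation}\label{eq:psiJ}
\Psi(S_r(F',x))\le\Psi((\Id-H_0)S)+\Pi\delta^5s^2.
\end{equation}

\myparagraph{The gain} Suppose $\chi_c(x)>0$, and let $a$ be a point of the net of $B(c,3R)$ within $\delta^2\rho$ of $x$. By \eqref{eq:growth}, $|T_c(F^l(x)-F^l(a))|\le\Pi\delta\rho s\le\rho s(c)$. So Lemma~\ref{lem:convex} and \eqref{eq:compare} give $\det(T^{-1}D\Xi_{c,l}(F^l(x))T^{-1})\ge\Pi^{-N}$. By concavity of $\log\det$, we get $\det\widetilde H_l\ge\Pi^{-N}$. Since $\|\widetilde H_l\|\le\Pi$ and $N=12m$,
\begin{equation}\label{eq:small}
\prod_{j=1}^m\sigma_{N+1-j}(\widetilde H_l)\ge\Pi^{-m}.
\end{equation}
Take $Z$ from Lemma~\ref{lem:psi}(iii), applied to $S$ and $H_0$. Then $\tr(ZH_0)\ge\|\widetilde H_0^{1/2}TZ^{1/2}\|^2$. Pass to $m$-th exterior powers, and use \eqref{eq:T}, \eqref{eq:small} and the fact that $w_{j-1}(S)\ge s$ for $j\le m$. This gives
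$$
\tr(ZH_0)^m\ge\prod_{j=1}^m\sigma_{N+1-j}(\widetilde H_0)\,\sigma_{N+1-j}(T)^2\,\sigma_j(Z)\ge(s^2/\Pi)^m.
$$
Together with \eqref{eq:psiJ}, this proves (d).

By \eqref{eq:small} and \eqref{eq:T}, each of $\widetilde H_l$ and $T$ has at most $m$ eigenvalues below $1/\Pi$. So $H_l=T\widetilde H_lT$ has at most $2m$ eigenvalues below $1/\Pi$, that is, $\sigma_{2m+1}(\Id-H_l)\le1-1/\Pi$. The norm of the $(2m+1)$-st exterior power is submultiplicative, so
$$\sigma_{2m+1}(J)^{2m+1}\le(1-1/\Pi)^{1/\delta}.$$
Hence $\sigma_{2m+1}(J)\le\exp(-\delta^{-1/2})\le\delta^5$. As $S$ lies within distance $s$ of an $m$-dimensional subspace, we get $w_m(JS)\le s$ and $w_{3m}(JS)\le\delta^5s$. Now (c) follows from \eqref{eq:form}.
\end{proof}

\subsection{Proof of main embedding lemma}

We alternately flatten the map and add a block of scales to it. The idea of adding each scale orthogonally to the coarser ones is due to Tao \cite{Tao}, who relies on the smooth structure of the Heisenberg group. Here Lemma~\ref{lem:flat} takes the place of that structure.

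A block is first brought down to $\R^N$ by local random projections. This combination of Gaussian matrices, the local lemma and Kirszbraun's theorem is in the spirit of \cite{ABN,CGT,GK,BRS}.

\begin{lemma}\label{lem:jl}
Let $(\eta_c)$ be as in \eqref{eq:pou} at scale $r$, and let $Y$ be a $\delta^{41}r$-net. Let $f:X\to\ell_2$ and put $\hat f(y)=(\eta_c(y)f(y))_c$. Suppose the $N\times N$ matrices $P(y)$ satisfy $0\preceq P(y)\preceq\Id$ and $\tr P(y)\ge3N/4$. Then for some $\kappa=O(1)\delta^{-O(k/N)}$ there is $g:X\to\R^N$ such that
$$|g(y)|\le\kappa|f(y)|,\qquad|g(y)-g(z)|\le\kappa|\hat f(y)-\hat f(z)|\qquad(y,z\in X),$$
and $|P(y)^2(g(y)-g(z))|\ge|\hat f(y)-\hat f(z)|/\kappa$ for all $y,z\in Y$ with $d(y,z)\le6r$.
\end{lemma}

\begin{proof}
As $X$ is finite, we may assume that $\hat f$ takes values in a finite-dimensional space. Let $G$ be a matrix from that space to $\R^N$ with independent centered Gaussian entries of variance $1/N$. At least $N/2$ eigenvalues of $P(y)^2$ are $\frac14$ or more. By the standard $\chi^2$ tail bounds, for a fixed vector $v$, each of the events $|Gv|>\frac\kappa2|v|$ and $|P(y)^2Gv|<|v|/\kappa$ has probability at most $(O(1)/\kappa)^{N/2}$.

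Call a pair $y,z\in Y$ with $0\le d(y,z)\le6r$ bad if one of these events occurs for $v=\hat f(y)$ or for $v=\hat f(y)-\hat f(z)$. This depends only on the columns of $G$ that belong to centers $c\in B(y,9r)$. So it is independent of all but $\delta^{-O(k)}$ of the other such events. By the Lov\'asz local lemma, for $\kappa$ as stated, some $G$ has no bad pair.

If $d(y,z)>6r$, then $\hat f(y)$ and $\hat f(z)$ are orthogonal. Hence $G$ is $\kappa$-Lipschitz on $\hat f(Y)\cup\{0\}$. By Kirszbraun's theorem this restriction extends to a $\kappa$-Lipschitz map $\Phi$ on the whole space. Take $g=\Phi\circ\hat f$.
\end{proof}

For $R\in\{\delta^{30i}:i\in\Z\}$, let $I(R)=\{j\in I:\delta^{60}R<2^j\le\delta^{30}R\}$. These blocks partition $I$. Split them into three classes according to $i\bmod3$. For each class we construct a map into $\R^N$ that satisfies the upper bounds of Lemma~\ref{lem:main}, and the lower bound for all $j$ in that class. The direct sum of the three maps then proves the lemma.

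\myparagraph{The construction} List the radii of the nonempty blocks of one class as $R_i=\delta^{90i}R_0$ for $0\le i<h$, where $h\le|I|$, and put $R_h=\delta^{90h}R_0$. We define maps $F_0=0,F_1,\dots,F_h$, and the last of these is the output. Put
$$
\theta_i=R_i^{-\e},\qquad s_i(x)=w_m(S_{R_i}(F_i,x)),\qquad\omega_i(x)=\theta_i+\delta s_i(x).
$$
Consider stage $i$, and drop the subscript from $R_i,\theta_i,s_i,\omega_i$. By \eqref{eq:slow}, $\log\omega$ is $(1/R)$-Lipschitz.

Apply Lemma~\ref{lem:flat} to $F_i$ to get $F'$, and let $r=\delta^{20}R$. Let $(\eta_c)$ and $(\chi_c)$ be the partition of unity at scale $r$. By Lemma~\ref{lem:flat}(c), there are orthogonal projections $P_c$ of rank $N-3m=3N/4$ with $|P_cV|\le\delta^3s(c)$ for all $V\in S_r(F',c)$. Set $P(y)=\sum_c\chi_c(y)P_c$ and $f=\bigoplus_{j\in I(R)}f_j$. Take $g$ from Lemma~\ref{lem:jl}, and define
$$F_{i+1}=F'+u,\qquad u(y)=\omega(y)P(y)g(y).$$

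\myparagraph{Estimates for one stage} The map $f$ is $\Pi$-Lipschitz and $|f|\le\Pi\delta^{10}r$. By \eqref{eq:pou}, $|\nabla_e\hat f|$ and $|\nabla_ef|$ differ by at most $\Pi\delta^{10}$. Thus
\begin{equation}\label{eq:g}
|g|\le\Pi\delta^{10}r,\qquad|\nabla_eg|\le\kappa|\nabla_ef|+\Pi\delta^{10}\le\Pi.
\end{equation}
Together with Lemma~\ref{lem:flat}(a), this gives
\begin{equation}\label{eq:move}
|F_{i+1}(x)-F_i(x)|\le\delta^6R_i\omega_i(x).
\end{equation}
Fix $x$ and $e=(y,z)$, and now let $\Pi_e=\Pi\exp(O(d(x,e)/r))$. We have
\begin{equation}\label{eq:u}
\nabla_eu=\omega(y)P(y)\nabla_eg+\sum_c\nabla_e(\omega\chi_c)P_cg(z),\qquad\sum_c|\nabla_e(\omega\chi_c)|\,|g(z)|\le\Pi_e\delta^{10}\omega(x).
\end{equation}
By \eqref{eq:slow}, every $P_c$ occurring here satisfies $|P_cV|\le\Pi_e\delta^2\omega(x)$ for all $V\in\conv S_r(F',x)$. For such $V$, therefore,
\begin{equation}\label{eq:orth}
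|\nabla_eu|\le\Pi_e\omega(x),\qquad|\langle\nabla_eu,V\rangle|\le\Pi_e\delta^2\omega(x)^2.
\end{equation}
The weight $\exp(-d(x,e)/R_{i+1})$ absorbs the exponential in $\Pi_e$. So each element of $S_{R_{i+1}}(F_{i+1},x)$ differs from an element of $\conv S_r(F',x)$ by a vector of length at most $\Pi\omega(x)$. The corresponding inner products differ by at most $\Pi\omega(x)^2$.

This has two consequences. First, $s_{i+1}\le2s_i+\Pi\omega_i$ by Lemma~\ref{lem:flat}(c). Since $\e\le k/N$, it follows that
\begin{equation}\label{eq:omega}
\omega_{i+1}(x)\le\omega_i(x)/\delta.
\end{equation}
Second, write $\Psi_i=\Psi(S_{R_i}(F_i,x))$. Lemmas~\ref{lem:psi} and \ref{lem:flat}(d) give
$$
\Psi_{i+1}\le\Psi_i-s_i(x)^2/\Pi+\Pi\big(\theta_i^2+\delta^2s_i(x)^2\big)\le\Psi_i-s_i(x)^2/\Pi+\Pi\theta_i^2.
$$
We have $\Psi_0=0$ and $\Psi_{i+1}\ge0$. Moreover $\sum_{l\le i}\theta_l^2\le O(\min\{|I|,1/\e\})\theta_i^2\le O(L^2)\theta_i^2$. Telescoping yields the key estimate
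\begin{equation}\label{eq:key}
\sum_{l\le i}\big(\theta_l^2+s_l(x)^2\big)\le\Pi L^2\theta_i^2\qquad(0\le i<h,\ x\in X).
\end{equation}
In particular $\omega_i\le\Pi L\theta_i$. The required bound on $|F_h|$ now follows from \eqref{eq:move}.

\myparagraph{The upper bound} Fix $e=(y,z)$, write $d=d(y,z)$, and use the estimates above with $x=y$. Consider a stage with $d\le r$. By \eqref{eq:g} and \eqref{eq:u}, $|\nabla_eu|\le\kappa\theta|\nabla_ef|+\Pi\delta(\theta+s(y))$. Then Lemma~\ref{lem:flat}(b) and \eqref{eq:orth} give
$$
|\nabla_eF_{i+1}|^2\le|\nabla_eF_i|^2+2\kappa^2\theta_i^2\sum_{j\in I(R_i)}|\nabla_ef_j|^2+\Pi\delta^2\big(\theta_i^2+s_i(y)^2\big).
$$
Here $\theta_i\le2^{-\e j}$ for $j\in I(R_i)$, and $\theta_i\le d^{-\e}$. By \eqref{eq:L} and \eqref{eq:key}, the slope of $e$ after all these stages is $O(\kappa Ld^{-\e})$.

At most one stage has $r<d\le R$. At that stage, flattening adds at most $\delta^3s(y)^2\le L^2d^{-2\e}$ to the squared slope, and $|\nabla_eu|\le\Pi\delta^{10}\omega(y)\le Ld^{-\e}$ by \eqref{eq:g}. By \eqref{eq:move}, the stages with $R_i<d$ move each point by at most $\sum_{R_i<d}\Pi\delta^6LR_i^{1-\e}\le Ld^{1-\e}$ in total. Hence $|F_h(y)-F_h(z)|\le O(\kappa L)d^{1-\e}$.

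\myparagraph{The lower bound} Suppose that $j\in I(R_i)$, $2^{j-1}\le d\le2^{j+1}$ and $|\nabla_ef_j|\ge1$. At stage $i$ we then have $\delta^{60}R/2\le d\le2\delta^{10}r$ and $|\nabla_e\hat f|\ge\frac12$. Choose $y',z'\in Y$ within distance $\delta^{41}r\le2\delta d$ of $y$ and $z$. The maps $\hat f$ and $g$ are $\Pi$-Lipschitz, and $\|P(y)-P(y')\|\le\delta$. So Lemma~\ref{lem:jl}, applied to $y',z'$, gives
$$|P(y)^2\nabla_eg|\ge\frac1{2\kappa}-\Pi\delta\ge\frac1{3\kappa}.$$
Using \eqref{eq:u} and $|P(y)\nabla_eF'|\le\Pi\delta^2\omega(y)$, we obtain
$$|\nabla_eF_{i+1}|\ge|P(y)\nabla_eF_{i+1}|\ge\omega_i(y)/(4\kappa).$$
By \eqref{eq:move} and \eqref{eq:omega}, the later stages move $y$ and $z$ by a total of at most $\delta^{90}R_i\omega_i(y)\le2\delta^{30}d\,\omega_i(y)$. Therefore
$$|F_h(y)-F_h(z)|\ge\frac{\theta_id}{5\kappa}\ge\frac{\delta^{60\e}}{10\kappa}\,d^{1-\e}.$$
Both $\kappa$ and $\delta^{-60\e}$ are $O(1)N^{O(k/N)}$, so Lemma~\ref{lem:main} is proved.\qed

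\begin{remark}\label{rem:gap}
Flattening works already in dimension $O(k)$. For $\e=0$, the factor $N^{O(k/N)}$ enters the distortion only through Lemma~\ref{lem:jl}, where a neighborhood contains $k^{O(k)}$ net points rather than $2^{O(k)}$. We do not know whether this loss can be avoided.
\end{remark}

\section{Snowflakes and $\ell_p$ embeddings}

\begin{proof}[Proof of Theorem~\ref{thm:snow}]
The target is finite-dimensional, so by compactness it suffices to treat finite subsets $X_0\subseteq X$. Let $k=8\log_2\lambda$. Choose a multiple of twelve $N=\Theta(k/\gamma)$, large enough that the lemmas apply and $\Upsilon^2=O_\gamma(k^\gamma)$. Put $\e_0=\min\{\e,k/N\}$ and $d_0=d^{(1-\e)/(1-\e_0)}$. The exponent lies in $[\frac12,1]$, so $(X_0,d_0)$ is a metric space with doubling constant at most $\lambda^4$.

Apply Lemma~\ref{lem:scales} to $(X_0,d_0)$, with $d'=d_0$ and an interval $I$ containing all its scales. The resulting maps satisfy $|f_j(x)-f_j(y)|\le O(k)\min\{d_0(x,y),2^j\}$. Summing two geometric series gives \eqref{eq:L} for $d_0$ and $\e_0$, with $L=O(k/\sqrt{\e_0})=O_\gamma(k/\sqrt\e)$. Lemma~\ref{lem:main} now embeds the metric $d_0^{1-\e_0}=d^{1-\e}$ in $\R^{3N}$ with distortion $\Upsilon^2L$.
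\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Follow the proof of Theorem~\ref{thm:main} with $N=\Theta(\log\lambda)$, and put $q=\lfloor D/(6N)\rfloor=O(M)$. Split each $I_b$ into $q$ intervals of length at most $\lceil M/q\rceil$, some possibly empty. Apply Lemma~\ref{lem:main} to each interval separately, with $\e=0$ and $L=N\sqrt{\lceil M/q\rceil}$. Sum the maps that have the same position within $I_b$ and the same parity of $b$.

As before, this gives $2q$ maps into $\ell_2^{3N}$, each of them $O(\Upsilon L)$-Lipschitz. Every pair $x,y$ is sent to distance at least $d(x,y)/(4\Upsilon)$ by one of them. Their concatenation embeds $X$ in $\ell_p^{6Nq}$ with distortion
$$O\big(\Upsilon^2L\,q^{1/p}\sqrt N\big)=(\log\lambda)^{O(1)}\frac{\sqrt{\log n}}{D^{1/2-1/p}}.\qedhere$$
\end{proof}

\end{document}
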